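\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\weakly}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
{\Large\bf Quasistatic crack growth in thin brittle plates:\\ a Griffith-Kirchhoff evolution derived from\\ three-dimensional nonlinear elasticity\\}
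\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a thin plate of frame indifferent brittle material whose toughness is scaled so that finite bending and fracture compete. We prove that its three-dimensional quasistatic crack evolutions converge, as the thickness tends to zero, to a quasistatic evolution of a two-dimensional Griffith-Kirchhoff model. The limiting deformations are isometric immersions with cracks and creases, and the energies converge at every time. Nothing is assumed about the geometry of the cracks, and the model is not regularized. In particular, we obtain the existence of crack evolutions for inextensible sheets. The main obstacle is that the jump transfer lemma is incompatible with the isometry constraint. We overcome it by showing that an isometric immersion can be continued exactly across a line, with controlled bending energy, if one allows slits of small total length.
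\end{abstract}

\tableofcontents

\section{Introduction}

A thin sheet bends far more easily than it stretches. Friesecke, James and M\"uller \cite{FJM} made this precise by deriving Kirchhoff's plate theory from three-dimensional nonlinear elasticity: at energies of order $h^3$, $h$ being the thickness, the midsurface is deformed isometrically and its energy is quadratic in the second fundamental form. A brittle sheet can also tear. It is natural to ask whether the growth of its cracks is governed by a two-dimensional theory as well.

In the variational formulation of Griffith's theory by Francfort and Marigo \cite{FM}, crack growth is determined by three principles: cracks do not heal, the current state minimizes the sum of bulk and surface energy among states with larger cracks, and the total energy changes by the work of the loads. Such quasistatic evolutions were constructed for general cracks by Francfort and Larsen \cite{FL} in antiplane shear, by Dal Maso, Francfort and Toader \cite{DFT} in finite elasticity, and by Friedrich and Solombrino \cite{FSo} in planar linearized elasticity. For a planar linearization result see \cite{FSS}. These works rest on the \emph{jump transfer lemma} of \cite{FL}, which allows one to pass to the limit in the minimality condition.

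For thin films in the membrane regime both the static limit \cite{BF} and the limit of evolutions \cite{Bab} are known. For linearly elastic plates see \cite{BH,AT} and, for an evolution problem, \cite{FPZ}. In the nonlinear bending regime Schmidt \cite{Sch} derived a static theory for planar beams. His proof uses the two-dimensional rigidity theorem of \cite{FSch}, and he raised the problem of a corresponding Griffith plate theory. Static bending theories for plates with voids were then obtained by Santilli and Schmidt \cite{SS} under a `minimal droplet' assumption, and by Friedrich, Kreutz and Zemas \cite{FKZ} with a curvature regularization of the voids. We know of no result on crack growth in this regime, not even of an existence theorem for the expected limit model.

In this article we solve the evolution problem for plates. We start from the energy
$$ \int_{S\times(-h/2,h/2)} W(\nabla v)\,dx+\beta h^2\,\Hm^2(\Gamma) $$
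of a deformation $v$ which may jump on an arbitrary rectifiable crack $\Gamma$, and add time dependent loads. Theorem \ref{theo:main} states that the quasistatic evolutions of this model converge to quasistatic evolutions for the functional
$$ \frac1{24}\int_S \Q_2(\II_y)\,dx'+\beta\,\Hm^1(\Gamma),\qquad (\nabla y)^T\nabla y=\Id,\quad J_y\cup J_{\nabla y}\subset\Gamma . $$
The static $\Gamma$-limit is obtained along the way. It does not suffice for the convergence of evolutions, and there are three issues to resolve.

1.\ The cracks at thickness $h$ are close to the limiting crack but do not coincide with it. To move the jump of a competitor onto them, one has to continue the competitor from either side across its own jump set. The reflection used in \cite{FL} would create a new crease along the whole crack. Cut-off functions and mollification destroy the isometry constraint, and only strains of order $h$ can be afforded, while the cracks may approach their limit arbitrarily slowly. Nor can one follow the rulings of a developable surface, because the competitor may have a dense jump set. Our main tool, Theorem \ref{theo:ext}, provides an \emph{exact} isometric continuation. It consists of a dyadic hierarchy of shallow pleats, separated by slits of small total length.

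2.\ A crease is not a jump of the limiting deformation, so it cannot be located by level sets of the deformations. We construct an approximate rotation field whose jump set lies, up to vanishing area, \emph{inside} the given three-dimensional crack, and use its level sets instead.

3.\ The two-dimensional rigidity theorem of \cite{FSch} is not at our disposal. We show that two weaker statements suffice: an estimate for small cracks with an error superlinear in the crack area, and a qualitative statement for large cracks.

Several ingredients are adapted from earlier work. The interpolation of local rotations follows \cite{FJM,Sch}, the use of level sets follows \cite{FL}, and the treatment of the time variable follows \cite{DFT}. Our notion of limiting crack is a local variant of the $\sigma$-convergence of Giacomini and Ponsiglione \cite{GP}. Adjusting the end of a developable strip through the curvatures of a framed curve is an idea of Hornung \cite{Hor}, and folds which refine towards a boundary are familiar from compressed films \cite{BCDM}. Isometric immersions without slits are constructed from framed curves, under compatibility conditions, in \cite{SF}.

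\begin{notation}
We write $x=(x',x_3)$, $I=(-\frac12,\frac12)$, and identify $\R^2$ with $\R^2\times\{0\}$. Functions of $x'$ are also regarded as functions of $x$. The matrix with columns $a,b,c$ is $(a\mid b\mid c)$. Inclusions between cracks are understood up to sets of zero surface measure. The parameter $h\in(0,1]$ runs through a sequence tending to $0$, and constants $c,C>0$ do not depend on it.
\end{notation}

\section{Main results}

Let $S\subset\R^2$ be a bounded Lipschitz domain and $\Omega=S\times I$. The plate is clamped on a possibly empty open set $S_D\subset S$ with Lipschitz boundary. It may break along $\partial S_D$. We fix $\beta,T>0$ and assume the following on $W:\R^{3\times3}\to[0,\infty)$.
\begin{itemize}
\item[(i)] Regularity: $W$ is continuous, and $C^2$ near $\SO(3)$.
\item[(ii)] Frame indifference: $W(RX)=W(X)$ for $R\in\SO(3)$.
\item[(iii)] Growth: $c\dist^2(X,\SO(3))\le W(X)\le C\dist^2(X,\SO(3))$.
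\end{itemize}
The loads have the potential $h^2F(t,x',y)$ per unit volume. Here $F:[0,T]\times S\times\R^3\to\R$ is measurable in $x'$, $F$ and $\partial_tF$ are continuous in $(t,y)$, and for a modulus of continuity $\omega$
\begin{equation}\label{eq:F}
\begin{gathered}
c|y|^2-C\le F\le C(1+|y|^2),\qquad |\partial_tF|\le C(1+|y|),\\
|\partial_tF(t,x',y)-\partial_tF(s,x',y)|\le\omega(|t-s|)(1+|y|).
\end{gathered}
\end{equation}
An example is $F=k(x')|y-g(t,x')|^2-f(t,x')\cdot y$ with $c\le k\le C$ and $f,g\in C^1([0,T];L^\infty)$. It describes a sheet under body forces which is pulled by springs. We set
$$L(t,y)=\int_\Omega F(t,x',y)\,dx,\qquad \dot L(t,y)=\int_\Omega\partial_tF(t,x',y)\,dx.$$

We rescale by $y(x)=v(x',hx_3)$ and write $\nabla_hy=(\partial_1y\mid\partial_2y\mid h^{-1}\partial_3y)$. For $h>0$ the admissible deformations are
$$\A^h=\{y\in GSBV^2(\Omega;\R^3)\cap L^2:\ y(x)=(x',hx_3)\text{ on }S_D\times I\},$$
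see Section \ref{sec:prelim}, and we put $J(y)=J_y$. A \emph{crack} is a countably rectifiable set $\Gamma\subset\Omega\setminus(S_D\times I)$ of finite area. With $\nu$ its normal, let
$$\W^h(y)=h^{-2}\int_\Omega W(\nabla_hy)\,dx,\qquad \Hm_h(\Gamma)=\int_\Gamma|(\nu',h^{-1}\nu_3)|\,d\Hm^2 .$$

To describe the limit, for $U\subset\R^2$ let $\Iso(U)$ be the set of all $y\in GSBV^2(U;\R^3)\cap L^2$ whose frame
$$R_y=(\partial_1y\mid\partial_2y\mid n_y),\qquad n_y=\partial_1y\wedge\partial_2y,$$
belongs to $SBV^2(U;\SO(3))$. For such $y$ we put $J(y)=J_y\cup J_{R_y}$ and $\II_y=(\nabla y)^T\nabla n_y$. For $h=0$ a crack is a countably rectifiable subset of $S\setminus S_D$ of finite length, $\Hm_0=\Hm^1$, and
$$\A^0=\{y\in\Iso(S):y(x')=x'\text{ on }S_D\},\qquad \W^0(y)=\frac1{24}\int_S\Q_2(\II_y)\,dx'.$$
Here $\Q_3$ is the Hessian of $W$ at $\Id$ and $\Q_2(X)=\min_{d\in\R^3}\Q_3(\hat X+d\otimes\e_3)$, where $\hat X$ is $X\in\R^{2\times2}$ extended by zeros. For $h\ge0$ and $J(y)\subset\Gamma$ the total energy is
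$$\E^h(t,y,\Gamma)=\W^h(y)+L(t,y)+\beta\Hm_h(\Gamma).$$
For $h>0$ this is the physical energy divided by $h^3$.

\begin{defn}\label{def:evol}
Let $h,\eps\ge0$ and let $\Gamma_*$ be a crack. An \emph{$\eps$-evolution of $\E^h$ starting from $\Gamma_*$} assigns to each $t\in[0,T]$ a deformation $y(t)\in\A^h$ and a crack $\Gamma(t)\supset J(y(t))$ such that $\E^h(t):=\E^h(t,y(t),\Gamma(t))$ satisfies the following.
\begin{itemize}
\item[(i)] Initial state: $\E^h(0)\le\E^h(0,z,\Gamma_*\cup J(z))+\eps$ for all $z\in\A^h$.
\item[(ii)] Irreversibility: $\Gamma_*\subset\Gamma(s)\subset\Gamma(t)$ for $s\le t$.
\item[(iii)] Stability: $\E^h(t)\le\E^h(t,z,\Gamma(t)\cup J(z))+\eps$ for all $t$ and $z\in\A^h$.
\item[(iv)] Energy: $s\mapsto\dot L(s,y(s))$ is integrable and, for all $t$,
$$\E^h(t)\le\E^h(0)+\int_0^t\dot L(s,y(s))\,ds+\eps.$$
\end{itemize}
It is a \emph{quasistatic evolution} if $\eps=0$ and equality holds in (iv).
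\end{defn}

Quasistatic evolutions for $h>0$ are those studied in \cite{DFT} for quasiconvex $W$. Allowing $\eps>0$ also covers the time incremental scheme and makes convexity assumptions unnecessary. Our main result is the following.

\begin{theorem}[convergence of evolutions]\label{theo:main}
Let $\Gamma_*\subset S$ be a crack, $\eps_h\to0$, and let $(y^h,\Gamma^h)$ be $\eps_h$-evolutions of $\E^h$ starting from $\Gamma_*\times I$. There are a subsequence, independent of $t$, and a quasistatic evolution $(y,\Gamma)$ of $\E^0$ starting from $\Gamma_*$ such that for every $t\in[0,T]$:
\begin{itemize}
\item[(i)] $\E^h(t,y^h(t),\Gamma^h(t))\to\E^0(t,y(t),\Gamma(t))$.
\item[(ii)] $\Hm_h(\Gamma^h(t))\to\Hm^1(\Gamma(t))$, and the projections of the measures $\Hm_h\lfloor\Gamma^h(t)$ onto $S$ converge weakly* to $\Hm^1\lfloor\Gamma(t)$.
\item[(iii)] The sequence $y^h(t)$ is precompact in $L^2$ and $y(t)$ is one of its accumulation points. Every accumulation point $\hat y$ minimizes $\W^0+L(t,\cdot)$ on $\{z\in\A^0:J(z)\subset\Gamma(t)\}$. Along the corresponding subsequence, $\nabla_hy^h(t)\to R_{\hat y}$ in $L^2$ and $\W^h(y^h(t))\to\W^0(\hat y)$.
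\end{itemize}
\end{theorem}

\begin{corollary}[existence]\label{cor:exist}
For every crack $\Gamma_*\subset S$ there is a quasistatic evolution of $\E^0$ starting from $\Gamma_*$.
\end{corollary}

Both results are proved in Section \ref{sec:evol}. They rely on the following solution of the Cauchy problem for isometric immersions, proved in Section \ref{sec:ext}. The hypothesis $R\e_2\cdot R'\e_1=0$ says that the prescribed curve has no geodesic curvature.

\begin{theorem}[isometric extension]\label{theo:ext}
There are universal constants $\eps_0,c_1,C>0$ with the following property. Let $\ell>0$, $0<\eps\le\eps_0$, $\gamma\in W^{2,2}((0,\ell);\R^3)$ and $R\in W^{1,2}((0,\ell);\SO(3))$ with
$$\gamma'=R\e_1,\qquad R\e_2\cdot R'\e_1=0,\qquad \ell\int_0^\ell|R'|^2\le c_1\eps^8 .$$
Then there is $u\in\Iso((0,\ell)^2)$ with traces $u=\gamma$ and $R_u=R$ on $\{x_2=0\}$ such that $|u(x')-\gamma(x_1)|\le C\ell$ and
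$$\Hm^1(J(u))\le C\eps\ell,\qquad \int_{(0,\ell)^2}|\nabla R_u|^2\le C\eps^{-7}\ell\int_0^\ell|R'|^2 .$$
\end{theorem}

\begin{rem}
\begin{enumerate}
\item A straight segment along which the frame twists uniformly satisfies the hypotheses, if the twist is small. It has no $C^2$ isometric extension, since $\II_{11}=0$ and $\det\II=0$ force $\II_{12}=0$. Thus Theorem \ref{theo:ext} is not a statement about continuing rulings.
\item Lemma \ref{lemma:carried} and Propositions \ref{prop:comp} and \ref{prop:transfer} (with $K=\Gamma^h=\emptyset$) contain the static result: the functionals $\W^h(y)+\beta\Hm_h(J_y)$ $\Gamma$-converge in $L^2$ to $\W^0(y)+\beta\Hm^1(J(y))$.
\item As in \cite{SS,FKZ}, the upper bound on $W$ excludes a determinant constraint. As in \cite{DFT}, the coercivity of $F$ keeps broken pieces from escaping to infinity. We do not treat self-contact or clamps which move relative to each other.
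\end{enumerate}
\end{rem}

\section{Preliminaries: $SBV$ and geometric rigidity}\label{sec:prelim}

We refer to \cite{AFP} and \cite[Section 2]{DFT} for the function spaces. Let $U\subset\R^d$ be a bounded Lipschitz domain. A map $v:U\to\R^m$ lies in $GSBV^2$ if the truncations of its components lie in $SBV(U)$, its approximate gradient $\nabla v$ is in $L^2$, and $\Hm^{d-1}(J_v)<\infty$. Here $J_v$ is the jump set of the bounded function $\arctan v$, taken componentwise. We write $SBV^2=SBV\cap GSBV^2$. The reduced boundary of a set $P$, relative to the domain under consideration, is $\partial^*P$. For scalar $u$ and Borel sets $B$ the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_\R\Hm^{d-1}\big(B\cap\partial^*\{u>s\}\setminus J_u\big)\,ds=\int_B|\nabla u|\,dx .
\end{equation}
On $\Omega$ the same holds with $\Hm_h$ and $\nabla_h$, by rescaling. We use three further results.

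\begin{theorem}[{\cite[Theorems 4.7 and 4.8]{AFP}}]\label{theo:SBV}
Let $u_k\in SBV(U;\R^m)$ be uniformly bounded, with $\Hm^{d-1}(J_{u_k})\le C$ and $(\nabla u_k)$ equiintegrable. Then a subsequence converges in $L^1$ to some $u\in SBV$, with $\nabla u_k\weakly\nabla u$ in $L^1$ and $\Hm^{d-1}(J_u)\le\liminf\Hm^{d-1}(J_{u_k})$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CDM}}]\label{theo:CDM}
Let $1<p<q<\infty$ and $w\in W^{1,1}(U;\R^d)$ with $\dist(\nabla w,\SO(d))\le f+g$, where $f\in L^p$, $g\in L^q$. Then $\nabla w=R+X_1+X_2$ with $R\in\SO(d)$ constant, $\|X_1\|_{L^p}\le C\|f\|_{L^p}$ and $\|X_2\|_{L^q}\le C\|g\|_{L^q}$, where $C=C(U,p,q)$.
\end{theorem}

\begin{theorem}[\cite{CGP}]\label{theo:CGP}
Let $v\in SBV(U;\R^m)$ with $\nabla v\in L^\infty$ and $\Hm^{d-1}(J_v)<\infty$.
\begin{itemize}
\item[(i)] The distribution $\operatorname{Curl}\nabla v$ is a measure concentrated on $J_v$.
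\item[(ii)] If $m=d$ and $\nabla v\in\SO(d)$ a.e., then $v=\sum_ir_i\chi_{P_i}$ for rigid motions $r_i$ and an at most countable partition $(P_i)$ of $U$ whose perimeters have finite sum.
\end{itemize}
\end{theorem}

By (i), a bounded $z\in\Iso(U)$ satisfies $\partial_1\partial_2z=\partial_2\partial_1z$ a.e., all derivatives being approximate ones. Hence
\begin{equation}\label{eq:geod}
R_z\e_2\cdot\partial_1R_z\e_1=-\partial_1z\cdot\partial_1\partial_2z=-\tfrac12\partial_2|\partial_1z|^2=0\quad\text{a.e.}
\end{equation}
This holds in any rotated system of coordinates.

\section{Limiting cracks, rotations and compactness}

We first say in which sense a planar set is a limit of three-dimensional cracks. We then show that sequences of bounded energy converge, and that the cracks and creases of the limit arise in this way.

\subsection{Limiting cracks}

For a disc $B=B_r(x)\subset S$ and a unit vector $\nu\in\R^2$ let $B^+=\{x'\in B:(x'-x)\cdot\nu>0\}$. For a crack $\Gamma\subset\Omega$ we set
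$$m_h(\Gamma;x,r,\nu)=\inf\big\{\Hm_h(\partial^*P\setminus\Gamma)+r^{-1}|P\triangle(B^+\times I)|\big\},$$
where $P$ ranges over the sets of finite perimeter in $B\times I$. This quantity is at most $2r$, is even in $\nu$, and does not increase when $\Gamma$ grows. We say that a countably rectifiable set $K\subset S$ with normal $\nu_K$ is \emph{carried by} $(\Gamma^h)$ if
$$\lim_{r\to0}\limsup_{h\to0}r^{-1}m_h(\Gamma^h;x,r,\nu_K(x))=0\quad\text{for $\Hm^1$-a.e. }x\in K.$$
This property is preserved under countable unions of sets $K$ and under enlarging the $\Gamma^h$.

\begin{lemma}\label{lemma:carried}
\begin{itemize}
\item[(i)] Every crack $K\subset S$ is carried by $K\times I$.
\item[(ii)] If $K$ is carried by $(\Gamma^h)$, then every weak* accumulation point $\mu$ of the projections of $\Hm_h\lfloor\Gamma^h$ onto $S$ satisfies $\mu\ge\Hm^1\lfloor K$. In particular, $\Hm^1(K)\le\liminf\Hm_h(\Gamma^h)$.
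\end{itemize}
\end{lemma}

\begin{proof}
(i) Almost every $x\in K$ lies on a $C^1$ curve $M$ with $\Hm^1(B_r(x)\cap M\setminus K)=o(r)$. Take for $P$ the cylinder over one side of $M$.

(ii) Let $\varphi\in C_c^1(B_1;[0,1])$ and $\varphi_r=\varphi((\cdot-x)/r)$. For every $P$,
$$\Hm_h(\partial^*P)\ge\Big|\int_P\partial_\nu\varphi_r\,dx\Big|\ge r\int_{\nu^\perp}\varphi\,d\Hm^1-\|\nabla\varphi\|_{L^\infty}r^{-1}|P\triangle(B^+\times I)|.$$
Hence $\mu(\overline B_r(x))\ge r\int_{\nu^\perp}\varphi\,d\Hm^1-o(r)$ for a.e.\ $x\in K$. Letting $\varphi\nearrow1$, we see that $\mu$ has one-dimensional density at least $1$ at these points. The claim follows from \cite[Theorem 2.56]{AFP}.
\end{proof}

\subsection{Estimates on a single cell}

Let $Y=(-1,1)^2\times I$. For $v\in GSBV^2(Y;\R^3)$ we write
$$e=\int_Y\dist^2(\nabla v,\SO(3))\,dx,\qquad j=\Hm^2(J_v).$$
The first lemma uses a Lipschitz truncation in $SBV$ in the spirit of \cite[Section 5.4]{AFP}. What matters is that the exponents of $j$ exceed $1$.

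\begin{lemma}\label{lemma:small}
If $j\le1$, there are a Lipschitz map $w$, a rotation $R$ and functions $g,k\ge0$ such that
$$\|\nabla v-\nabla w\|_{L^1}\le C(e+j^{3/2}),\qquad|\nabla v-R|\le g+k,$$
where $\|g\|_{L^2}^2\le Ce$ and $\|k\|_{L^1}\le Cj^{6/5}$.
\end{lemma}

\begin{proof}
Put $Y_r(x)=Y\cap B_r(x)$ for $x\in Y$, $0<r\le3$, and $\delta=\dist(\nabla v,\SO(3))$. Fix $\kappa>0$ such that always $|Y_{r/2}(x)|>4\kappa r^3$. As $Y_r(x)$ is convex, the relative isoperimetric inequality gives a universal $c_\kappa>0$ such that any splitting of $Y_r(x)$ into two parts of volume at least $\kappa r^3$ has an interface of area at least $2c_\kappa r^2$.

Let $N_1$ be the set of $x$ with $\int_{Y_r(x)}\delta>r^3$ for some $r$. Let $N_2$ be the set of $x$ with $\Hm^2(J_v\cap Y_r(x))>c_\kappa r^2$ for some $r$. The Vitali covering lemma gives $|N_1|\le Ce$. It also gives $|N_2|\le C\sum r_i^3$ with $\sum r_i^2\le Cj$, so that $|N_2|\le Cj^{3/2}$.

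Let $x\notin N=N_1\cup N_2$ and let $u$ be a component of $v$. Choose the smallest interval $[s_-,s_+]$ for which $\{u<s_-\}$ and $\{u>s_+\}$ each have volume at most $\kappa r^3$ in $Y_r(x)$. For $s_-<s<s_+$ the set $\partial^*\{u>s\}\setminus J_v$ has area at least $c_\kappa r^2$ in $Y_r(x)$. Since $\int_{Y_r(x)}|\nabla u|\le Cr^3$, \eqref{eq:coarea} yields $s_+-s_-\le Cr$.

By the choice of $\kappa$, the intervals belonging to $(x,r)$ and $(x,r/2)$ intersect. So do those belonging to $(x,r)$ and $(\tilde x,r)$ if $\tilde x\notin N$ and $r=|x-\tilde x|$. Summing over dyadic radii shows that $|v(x)-v(\tilde x)|\le C|x-\tilde x|$ at points of approximate continuity outside $N$. Let $w$ be a $C$-Lipschitz extension from these points to $Y$. Then $\nabla w=\nabla v$ a.e.\ outside $N$, and
$$|\nabla v-\nabla w|\le(\delta+C)\chi_N,\qquad\dist(\nabla w,\SO(3))\le(\delta+C\chi_{N_1})+C\chi_{N_2}.$$
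The first inequality gives the estimate for $\nabla v-\nabla w$. We apply Theorem \ref{theo:CDM} to the second one with $p=\frac54$ and $q=2$. As $\|\chi_{N_2}\|_{L^{5/4}}\le Cj^{6/5}$, we may take $g=|X_2|+\delta+C\chi_{N_1}$ and $k=|X_1|+C\chi_{N_2}$.
\end{proof}

\begin{lemma}\label{lemma:large}
For all $\Lambda,\eta>0$ there is $\bar e>0$ such that, if $j\le\Lambda$ and $e\le\bar e$, there is $R\in SBV(Y;\SO(3))$ with $\nabla R=0$ and
$$\|\nabla v-R\|_{L^1}\le\eta,\qquad\Hm^2(J_R\setminus J_v)\le\eta .$$
\end{lemma}

\begin{proof}
Let $v_k$ be any sequence with $j(v_k)\le\Lambda$ and $e(v_k)\to0$. It suffices to find such fields along a subsequence.

We first reduce to bounded maps by the piecewise Poincar\'e argument, cf.\ \cite{Fr}. Given $M>0$, by \eqref{eq:coarea} each component $u$ of $v_k$ admits an $s$ with
$$\sum_{n\in\mathbb Z}\Hm^2(\partial^*\{u>s+nM\}\setminus J_u)\le M^{-1}\|\nabla u\|_{L^1}.$$
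Replace $u$ by the remainder of $u-s$ modulo $M$. This is a bounded $SBV^2$ function with the same gradient. For large $M$, independent of $k$, the new jump set of $v_k$ has area at most $\eta/2$. So we may assume that $(v_k)$ is uniformly bounded, provided we prove the claim with $\eta/2$. By Theorem \ref{theo:SBV} we may also assume that $v_k\to v$ a.e., $\nabla v_k\weakly\nabla v$ in $L^2$, and that $\Hm^2\lfloor J_{v_k}$ converges weakly* to a measure $\mu$.

For a.e.\ $x$ we have $\mu(x+r\overline Y)=O(r^3)$. Rescaling Lemma \ref{lemma:small} to $x+rY$ and letting $k\to\infty$, we find a rotation from which $\nabla v$ has mean distance $O(r^{6/5})$ on $x+rY$. Thus $\nabla v\in\SO(3)$ a.e. The $L^2$ norms then converge, so that $\nabla v_k\to\nabla v$ strongly. By Theorem \ref{theo:CGP}, $v=\sum r_i\chi_{P_i}$ with pairwise distinct rigid motions $r_i$. Put $R_i=\nabla r_i$.

We claim that for fixed $i$, as $t\to0$,
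\begin{equation}\label{eq:tube}
\int_{\{|v-r_i|\le t\}}|\nabla v-R_i|=\sum_l|R_l-R_i|\,\big|P_l\cap\{|r_l-r_i|\le t\}\big|=o(t).
\end{equation}
If $R_l\ne R_i$, then $R_l-R_i$ has two equal nonzero singular values. Hence $\{|r_l-r_i|\le t\}$ lies in a tube of radius $Ct/|R_l-R_i|$ around a line, and the $l$-th term is $O(t^2)$. Moreover, almost every section of $P_l$ by a plane parallel to a given one has area at most the perimeter of $P_l$ in $\R^3$. So the $l$-th term is bounded by $Ct$ times this perimeter. As the perimeters are summable, \eqref{eq:tube} follows by dominated convergence.

By \eqref{eq:coarea} there are $t_k\in(t/2,t)$ such that $E_{i,k}=\{|v_k-r_i|<t_k\}$ satisfies
$$\Hm^2(\partial^*E_{i,k}\setminus J_{v_k})\le\frac2t\int_{\{|v_k-r_i|\le t\}}|\nabla v_k-R_i| .$$
By \eqref{eq:tube} the upper limit of this quantity as $k\to\infty$ tends to $0$ with $t$. The same holds for $|E_{i,k}\triangle P_i|$, because distinct rigid motions agree only on a null set. Choose first $n$ with $\sum_{i>n}|P_i|$ small, then $t$ small, and then $k$ large. The field equal to $R_i$ on $E_{i,k}\setminus\bigcup_{l<i}E_{l,k}$ for $i\le n$, and to $\Id$ elsewhere, has the required properties.
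\end{proof}

\subsection{Compactness and the lower bound}

\begin{prop}\label{prop:comp}
Let $y^h\in\A^h$ satisfy $\W^h(y^h)+\Hm_h(J_{y^h})+\|y^h\|_{L^2}\le C$. Then there are a subsequence and $y\in\A^0$ such that
\begin{itemize}
\item[(i)] $y^h\to y$ in $L^1$ and $\nabla_hy^h\to R_y$ in $L^2$,
\item[(ii)] $J(y)$ is carried by $(J_{y^h})$,
\item[(iii)] $\liminf\W^h(y^h)\ge\W^0(y)$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: Interpolated rotations.}
Consider the squares $q_a=a+(-h,h)^2$, $a\in h\mathbb Z^2$, which are contained in $S$. Let $\varphi_a$ be the bilinear hat function on $q_a$. Then $|\nabla\varphi_a|\le C/h$, and $\sum\varphi_a=1$ at distance more than $3h$ from $\partial S$. The maps $v_a(\xi)=h^{-1}y^h(a+h\xi',\xi_3)$ on $Y$ have energies $e_a$ and crack areas $j_a$ with
$$\sum e_a\le C,\qquad\sum j_a\le C/h .$$
For $\theta\in(0,1)$ let $\bar e(\theta)$ be given by Lemma \ref{lemma:large} with $\Lambda=1/\theta$ and $\eta=\theta^2$. We let $\theta=\theta_h\to0$ so slowly that $h/\bar e(\theta)\to0$. There are three kinds of cells.

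If $j_a\le\theta$, we call $a$ \emph{good} and take $w_a$ and $R_a$ from Lemma \ref{lemma:small}. If $\theta<j_a\le1/\theta$ and $e_a\le\bar e(\theta)$, we take $R_a$ from Lemma \ref{lemma:large}. There are at most $C/(\theta h)$ such cells. On the remaining cells, at most $C\theta/h+C/\bar e(\theta)$ in number, we set $R_a=\Id$. In each case we regard $R_a$ as a function on $q_a\times I$. Summing the cell estimates gives
\begin{equation}\label{eq:u}
u^h:=h^{-1}\sum_a\chi_{q_a\times I}|\nabla_hy^h-R_a|\le g^h+k^h,\qquad\|g^h\|_{L^2}\le C,\quad\|k^h\|_{L^1}\to0 .
\end{equation}
Here $g^h$ collects the functions $g$ of the good cells, and $k^h$ collects everything else. Indeed,
$$\|k^h\|_{L^1}\le Ch\Big(\theta^{1/5}\sum j_a+\frac{\theta^2}{\theta h}+\frac\theta h+\frac1{\bar e(\theta)}+\sum e_a\Big)\to0 .$$
In particular $(u^h)$ is equiintegrable.

Let $R^h=\sum\varphi_aR_a$, a bounded $SBV$ field. Where $\sum\varphi_a=1$, we have $\partial_3R^h=0$ and $\partial_iR^h=\sum\partial_i\varphi_a(R_a-\nabla_hy^h)$ for $i=1,2$. Hence on $S'\times I$, for any $S'\Subset S$ and small $h$,
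\begin{equation}\label{eq:R}
|\nabla_hR^h|\le C\min\{u^h,h^{-1}\},\quad|\nabla_hy^h-R^h|\le hu^h,\quad\Hm_h(J_{R^h}\setminus J_{y^h})\le C\theta .
\end{equation}

\emph{Step 2: Proof of (i).}
Apply Theorem \ref{theo:SBV} to $\Phi^h=(\arctan y^h,R^h)$ on $S'\times I$, for Lipschitz domains $S'$ exhausting $S$. As $(y^h)$ is bounded in $L^2$, the limit has the form $\Phi=(\arctan y,R)$ with $y\in L^2$, and $y^h\to y$ in $L^1(\Omega)$. It is independent of $x_3$, since $|D_3\Phi^h|(S'\times I)\le Ch$.

By \eqref{eq:R}, $\nabla_hy^h\to R$ in measure. Since $\dist(\nabla_hy^h,\SO(3))\to0$ in $L^2$, we get $R\in\SO(3)$ a.e.\ and convergence in $L^2$. The chain rule gives $\nabla y=(R\e_1\mid R\e_2)$. By \eqref{eq:u} and \eqref{eq:R}, $\|\nabla R\|_{L^2(S')}$ and $\Hm^1(J_\Phi\cap S')$ are bounded independently of $S'$. Thus $y\in\A^0$ and $R=R_y$.

\emph{Step 3: Proof of (ii).}
We may assume that $|\nabla_hy^h|+g^h\weakly\bar g$ in $L^2$. At a.e.\ $x\in J(y)$ some component $\psi$ of $\Phi$ has traces $\psi^-<\psi^+$, with the normal $\nu$ of $J(y)$. Let $\psi^h$ be the corresponding component of $\Phi^h$. We test $m_h$ with $P=\{\psi^h>s\}$ and average over $s$ in the middle third of $(\psi^-,\psi^+)$. By \eqref{eq:coarea} and \eqref{eq:R},
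$$\limsup_{h\to0}m_h(J_{y^h};x,r,\nu)\le\frac C{\psi^+-\psi^-}\Big(\int_{B_r(x)\times I}\bar g+\frac1r\sum_\pm\int_{B_r^\pm(x)}|\psi-\psi^\pm|\Big),$$
where $B_r^\pm(x)$ are the two half discs. The first integral is at most $Cr\|\bar g\|_{L^2(B_r(x)\times I)}=o(r)$. The second term is $o(r)$ by the definition of a jump point.

\emph{Step 4: The limiting strain.}
Set $G_a=h^{-1}(R_a^T\nabla_hy^h-\Id)$ and $G^h=\sum_{a\text{ good}}\varphi_aG_a$. Since $|G^h|\le u^h$, we may assume that $G^h\weakly G$ in $L^1$, with $G\in L^2$. We claim that the upper left $2\times2$ block $G''$ of $G$ satisfies
\begin{equation}\label{eq:moment}
\int_Ix_3G''\,dx_3=\tfrac1{12}\II_y .
\end{equation}
Let $f\in C_c^\infty(S)$, $\zeta(x_3)=\frac12(\frac14-x_3^2)$ and $i,l\in\{1,2\}$. For good $a$, the field $X_a(x)=\nabla w_a(h^{-1}(x'-a),x_3)$ is the rescaled gradient of a Lipschitz map. The function $\zeta f\varphi_a$ vanishes on the boundary of $q_a\times I$. Integration by parts therefore gives
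$$\int h^{-1}(R_a^TX_a-\Id)_{li}\,\zeta'f\varphi_a\,dx=\int(R_a^TX_a)_{l3}\,\zeta\,\partial_i(f\varphi_a)\,dx .$$
We sum over the good cells and replace $X_a$ by $\nabla_hy^h$. By Lemma \ref{lemma:small} the error is at most $Ch\sum_{a\text{ good}}(e_a+j_a^{3/2})\le C(h+\theta^{1/2})$.

For every $a$ we have $|(R_a^T\nabla_hy^h)_{l3}|\le|\nabla_hy^h-R_a|$. So the terms containing $\partial_if$ tend to $0$. For the same reason the cells which are not good can be added on the right hand side, at a cost of $C\|k^h\|_{L^1}$. We obtain
$$\int_\Omega G^h_{li}\,\zeta'f\,dx=\int_\Omega\zeta f\,(\nabla_hy^h\e_3)\cdot\partial_iR^h\e_l\,dx+o(1).$$
By \eqref{eq:R}, and distinguishing the cases $k^h\ge g^h$ and $k^h<g^h$,
$$|\nabla_hy^h-R^h|\,|\nabla R^h|\le C\big(k^h+h(g^h)^2\big)\to0\quad\text{in }L^1(S'\times I).$$
Thus $\nabla_hy^h$ may be replaced by $R^h$. Now $R^h\to R$ boundedly in measure and $\nabla R^h\weakly\nabla R$ in $L^1(S'\times I)$. Since $R\e_3\cdot\partial_iR\e_l=-(\II_y)_{li}$, $\zeta'=-x_3$ and $\int_I\zeta=\frac1{12}$, we arrive at \eqref{eq:moment}.

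\emph{Step 5: Proof of (iii).}
Let $\chi^h$ be the characteristic function of $\{u^h\le M_h\}$. If $M_h\to\infty$ slowly enough, frame indifference, Taylor expansion and the convexity of $\Q_3$ give, uniformly on $\Omega$,
$$h^{-2}W(\nabla_hy^h)\ge\chi^h\sum_{a\text{ good}}\varphi_ah^{-2}W(\Id+hG_a)\ge\tfrac12\Q_3(\chi^hG^h)-o(1).$$
By equiintegrability, $\chi^hG^h\weakly G$ in $L^1$. As $\Q_3$ depends only on the symmetric part of its argument, it follows that $\liminf\W^h(y^h)\ge\frac12\int_\Omega\Q_2(G'')$. By \eqref{eq:moment}, $x_3\II_y$ is the orthogonal projection of $G''(x',\cdot)$ onto the linear functions of $x_3$. Hence the last expression is at least $\frac12\int_\Omega\Q_2(x_3\II_y)=\W^0(y)$.
\end{proof}

\section{Pleats, slits and isometric extension}\label{sec:ext}

We now prove Theorem \ref{theo:ext}. The given curve is approximated by a rigid motion on each dyadic interval, and each of these motions is joined to the two belonging to the halves of its interval. The joints are wide, short, pleated bands with free lateral sides.

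\subsection{A single band}

A pleat of amplitude $b$ shortens a band by an amount of order $b^2$. We show that this slack can absorb any small misalignment of the two ends. The scaling is important: out-of-plane misalignments may be of order $b$, in-plane ones of order $b^2$.

\begin{lemma}\label{lemma:band}
There are $\mu_0,c_0,C>0$ with the following property. Let $0<b\le\mu\le\mu_0$, $\bar R\in\SO(3)$ and $\bar c\in\R^3$ satisfy $|\bar R-\Id|\le\mu$ and
$$|\bar R_{31}|+|\bar R_{32}|+|\bar c_3|\le\mu b,\qquad|\bar R_{21}|+|\bar c_1|+|\bar c_2-1+b^2|\le\mu b^2 .$$
Then there is a smooth isometric immersion $v:[-c_0/\mu,c_0/\mu]\times[0,1]\to\R^3$ with $|\nabla R_v|\le Cb$ such that $v(x')=x'$ near $\{x_2=0\}$ and $v(x')=\bar c+\bar R(x'-\e_2)$ near $\{x_2=1\}$.
\end{lemma}

\begin{proof}
For $k,\eta\in C_c^\infty(0,1)$ put $\xi=\e_1+\eta\e_2$. Define $R:[0,1]\to\SO(3)$ and $c:[0,1]\to\R^3$ by $R(0)=\Id$, $c(0)=0$ and
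$$R'w=bk\,R(\xi\wedge w)\quad(w\in\R^3),\qquad c'=R\e_2 .$$
If $\lambda_0\|\eta'\|_{L^\infty}\le\frac12$, then $(\lambda,t)\mapsto t\e_2+\lambda\xi(t)$ is a diffeomorphism of $[-\lambda_0,\lambda_0]\times[0,1]$ onto itself. Set
$$v(t\e_2+\lambda\xi(t))=c(t)+\lambda R(t)\xi(t).$$
Since $R'\xi=0$, differentiating in $\lambda$ and $t$ gives $\nabla v=(R\e_1\mid R\e_2)$. So $v$ is isometric with frame $R(t)$, and $|\nabla R_v|\le Cb|k|(1+|\eta|)$. It equals the identity near $\{x_2=0\}$ and $c(1)+R(1)(x'-\e_2)$ near $\{x_2=1\}$. It remains to achieve $(R(1),c(1))=(\bar R,\bar c)$ with $k$ bounded and $\|\eta'\|_{L^\infty}\le C\mu$.

Let $A(t)=\int_0^tk$ and $B(t)=\int_0^tk\eta$. The differential equation reads
$$R'\e_1=-bB'R\e_3,\qquad R'\e_2=bA'R\e_3,\qquad R'\e_3=b(B'R\e_1-A'R\e_2).$$
Therefore $R\e_3=\e_3+b(B\e_1-A\e_2)+O(b^2)$ and, up to errors $O(b^3)$,
$$R_{31}=-bB,\quad R_{32}=bA,\quad R_{21}=b^2\!\int_0^t\!AB',\quad R_{12}=b^2\!\int_0^t\!A'B,\quad R_{22}=1-\tfrac{b^2}2A^2 .$$
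Fix $A_0\in C_c^\infty(0,1)$ with $\int A_0=0$ and $\int A_0^2=2$. For $p\in\R^6$ let
$$k=A_0'+\sum_{i=1}^3p_ik_i,\qquad\eta=\sum_{i=1}^3p_{3+i}\eta_i,$$
with $k_i,\eta_i\in C_c^\infty(0,1)$ to be chosen. The rescaled endpoint map
$$\Psi(b,p)=\Big(\frac{R_{32}}b,\frac{c_3}b,\frac{c_2-1}{b^2},\frac{R_{31}}b,\frac{R_{21}}{b^2},\frac{c_1}{b^2}\Big)\Big|_{t=1}$$
extends smoothly across $b=0$, because the numerators are smooth in $(b,p)$ and vanish to the required order. We have
$$\Psi(0,p)=\Big(A(1),\ \int_0^1\!A,\ -\tfrac12\int_0^1\!A^2,\ -B(1),\ \int_0^1\!AB',\ \int_0^1\!(1-t)A'B\Big),$$
and in particular $\Psi(0,0)=(0,0,-1,0,0,0)$.

Put $V(t)=\int_0^tA_0$ and $N(t)=\int_t^1(1-s)A_0'(s)\,ds$. Integrating by parts, we find that $D_p\Psi(0,0)$ is block diagonal, with $3\times3$ blocks whose columns are
$$\int_0^1(1,\,1-t,\,V)\,k_i\,dt\qquad\text{and}\qquad\int_0^1(-1,\,A_0,\,N)\,A_0'\eta_i\,dt .$$
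The functions $1,1-t,V$ are linearly independent, since $V\ne0$ has compact support in $(0,1)$. The functions $1,A_0,N$ are linearly independent on any interval where $A_0'\ne0$. Indeed, differentiating $\alpha_1+\alpha_2A_0+\alpha_3N=0$ there gives $\alpha_2=\alpha_3(1-t)$, whence $\alpha_2=\alpha_3=0$ and $\alpha_1=0$. We can thus choose $k_i,\eta_i$, once and for all, so that $D_p\Psi(0,0)$ is invertible.

By assumption, the six rescaled coordinates of $(\bar R,\bar c)$ differ from $\Psi(0,0)$ by at most $2\mu$. As $b\le\mu\le\mu_0$, the implicit function theorem yields $p$ with $|p|\le C\mu$ for which $\Psi(b,p)$ equals these coordinates. The entries $R_{31},R_{32},R_{21}$ form a chart of $\SO(3)$ near $\Id$, and both $R(1)$ and $\bar R$ are within $C\mu$ of $\Id$. Hence $(R(1),c(1))=(\bar R,\bar c)$. Since $\|\eta'\|_{L^\infty}\le C\mu$, we may take $\lambda_0=c_0/\mu$.
\end{proof}

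\subsection{The dyadic construction}

\begin{proof}[Proof of Theorem \ref{theo:ext}.]
By scaling we may assume $\ell=1$. Let $c_1=\min\{c_0^2,1\}$ and, for $k\ge0$,
$$d_k=2^{-k},\qquad\eps_k=\eps\,2^{-k/10},\qquad s_k=\eps_kd_k,\qquad t_k=\sum_{i\ge k}s_i\le2s_k .$$
For a dyadic interval $D\subset(0,1)$ of length $d_k$ with midpoint $x_D$ we set
$$a_D=\Big(d_k\int_D|R'|^2\Big)^{1/2},\qquad\delta_D=\eps_k^{-6}s_ka_D^2,$$
and define the rigid motion
$$\rho_D(x')=\gamma(x_D)+R(x_D)\big((x_1-x_D)\e_1+(x_2-\delta_D)\e_2\big).$$
The shifts $\delta_D$ provide the slack. By hypothesis $a_D^2\le c_1\eps_k^8$, so that $\delta_D\le s_k$.

Let $D'$ be one of the two halves of $D$. We construct $u$ on $D'\times(t_{k+1},t_k)$ so that it equals $\rho_{D'}$ near the lower side and $\rho_D$ near the upper side. If $a_D=0$, then $\rho_D=\rho_{D'}$ and we use this map. Otherwise set
$$\mu=c_0\eps_k,\qquad b^2=(\delta_D-\delta_{D'})/s_k .$$
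As $\delta_{D'}\le2^{-3/2}\delta_D$, we have
\begin{equation}\label{eq:b}
\tfrac12\eps_k^{-6}a_D^2\le b^2\le\eps_k^{-6}a_D^2\le\mu^2 .
\end{equation}

Let $M(s)=R(x_{D'})^TR(s)$ for $s\in D$. Then $|M-\Id|\le a_D$. The skew matrix $X=R^TR'$ has $X_{21}=0$, so $M_{il}'=M_{i3}X_{3l}$ for $i,l\in\{1,2\}$. The in-plane entries therefore obey the quadratic bound
\begin{equation}\label{eq:quad}
|(M-\Id)_{il}|\le a_D^2,\qquad i,l\in\{1,2\}.
\end{equation}
With $x_*=(x_{D'},t_{k+1})$, the relative position of the two ends of the band is
$$\bar R=M(x_D),\qquad\bar c=s_k^{-1}R(x_{D'})^T\big(\rho_D(x_*+s_k\e_2)-\rho_{D'}(x_*)\big).$$
Using $\gamma'=R\e_1$ we compute
$$s_k\big(\bar c-(1-b^2)\e_2\big)=\int_{x_{D'}}^{x_D}(M-\bar R)\e_1\,ds+(t_k-\delta_D)(\bar R-\Id)\e_2 .$$
Together with \eqref{eq:b} and \eqref{eq:quad} this gives $|\bar R-\Id|\le a_D\le C\eps_k^3\mu$ and
\begin{align*}
|\bar R_{31}|+|\bar R_{32}|+|\bar c_3|&\le Ca_D/\eps_k\le C\eps_k^2b,\\
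|\bar R_{21}|+|\bar c_1|+|\bar c_2-1+b^2|&\le Ca_D^2/\eps_k\le C\eps_k^5b^2 .
\end{align*}
Thus Lemma \ref{lemma:band} applies if $\eps_0$ is small. With $v$ from that lemma we set
$$u(x')=\rho_{D'}(x_*)+s_kR(x_{D'})\,v\big((x'-x_*)/s_k\big)\quad\text{on }D'\times(t_{k+1},t_k).$$
This is well defined because $s_kc_0/\mu=d_k$, and it has the required values near the two sides. Above the height $t_0$ we set $u=\rho_{(0,1)}$.

Adjacent layers agree with the same rigid motion near each horizontal interface. So $u$ is smooth and isometric outside the vertical sides of the bands. Their total length is at most $\sum_k2^{k+1}s_k\le C\eps$. By \eqref{eq:b}, the band over $D'$ contributes at most
$$Cb^2s_k^{-2}\,s_kd_k\le C\eps_k^{-7}d_k\int_D|R'|^2$$
to $\int|\nabla R_u|^2$. Since $\sum_k\eps_k^{-7}d_k\le C\eps^{-7}$, the energy estimate follows. In the $k$-th layer we have $|u(x')-\gamma(x_1)|\le Cd_k$ and $|R_u(x')-R(x_1)|\le Cb+a_D\le C\eps_k$. Hence $u$ obeys the stated bound, belongs to $\Iso((0,1)^2)$, and has the prescribed traces.
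\end{proof}

\section{Jump transfer, stability and convergence of evolutions}\label{sec:evol}

We combine Theorem \ref{theo:ext} with the notion of a carried set to move the jumps of an isometric competitor onto given three-dimensional cracks. The main theorem then follows.

\subsection{Jump transfer under the isometry constraint}

\begin{prop}\label{prop:transfer}
Let $K\subset S$ be a crack carried by the cracks $(\Gamma^h)$, and let $z\in\A^0$. Then there are $z^h\in\A^h$ with $z^h\to z$ in $L^2$ and
$$\limsup_{h\to0}\W^h(z^h)\le\W^0(z),\qquad\limsup_{h\to0}\Hm_h(J_{z^h}\setminus\Gamma^h)\le\Hm^1(J(z)\setminus K).$$
\end{prop}

\begin{proof}
By a diagonal argument it suffices to obtain the three assertions up to arbitrarily small errors.

\emph{Step 1: Reductions.}
Since $\nabla z$ is bounded, \eqref{eq:coarea} gives levels $M\to\infty$ with $\Hm^1(\partial^*\{|z|<M\}\setminus J_z)\to0$. Replacing $z$ by the identity on $\{|z|\ge M\}$, we may assume that $z$ is bounded.

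Fix a small $\sigma>0$. The minimizer in the definition of $\Q_2(X)$ is linear in $X$, and $R_z^T(\nabla n_z\mid d)=\widehat{\II}_z+R_z^Td\otimes\e_3$. Hence there is $d\in C_c^\infty(S\setminus\overline{S_D};\R^3)$ with
\begin{equation}\label{eq:d}
\frac1{24}\int_S\Q_3\big(R_z^T(\nabla n_z\mid d)\big)\le\W^0(z)+\sigma .
\end{equation}
To a bounded isometry $u$ on a subset of $S$ we associate the map
$$\mathcal T^hu=u+hx_3n_u+\tfrac12h^2x_3^2d .$$
It jumps only on $J(u)\times I$, and $\nabla_h\mathcal T^hu=R_u+hx_3(\nabla n_u\mid d)+\frac12h^2x_3^2(\nabla d\mid0)$. In particular,
\begin{equation}\label{eq:dom}
h^{-2}W(\nabla_h\mathcal T^hu)\le C\big(|\nabla R_u|^2+|d|^2+h^2|\nabla d|^2\big).
\end{equation}
By dominated convergence, $\W^h(\mathcal T^hz)$ tends to the left hand side of \eqref{eq:d}. We will modify $\mathcal T^hz$ near $\Sigma=J(z)\cap K$. Below, $C$ does not depend on $\sigma$.

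\emph{Step 2: Covering.}
For a.e.\ $x\in\Sigma$ choose coordinates in which $x=0$ and the common normal of $J(z)$ and $K$ is $\e_2$. For all sufficiently small $r$ we have $B_{2r}\subset S$, and the square $Q=(-r,r)^2$ satisfies:
\begin{itemize}
\item[(a)] $\Hm^1(\Sigma\cap Q)\ge r$ and $\Hm^1(J(z)\cap Q\cap\{|x_2|>\sigma r\})\le\sigma r/4$;
\item[(b)] $\int_Q|\nabla R_z|^2\le\sigma^{10}$;
\item[(c)] $\limsup_hm_h(\Gamma^h;0,2r,\e_2)<\sigma^2r$;
\item[(d)] either $B_{2r}\cap S_D=\emptyset$ or, with a suitable orientation,
$$B_{2r}\cap\{x_2>\sigma^2r\}\subset B_{2r}\cap S_D\subset\{x_2>-\sigma^2r\}.$$
\end{itemize}
For (d) note that $\Sigma\cap S_D=\emptyset$, and that $\partial S_D$ is tangent to $\Sigma$ at a.e.\ common point. We call $Q$ \emph{clamped} in the second case.

Let $r_0\in(0,1)$. By the Vitali covering theorem for $\Hm^1$ there are finitely many such squares, with disjoint closures and $r=r_Q\le r_0$, which cover $\Sigma$ up to length $\sigma$. Their union $U$ satisfies, by (a),
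\begin{equation}\label{eq:sum}
\sum r_Q\le\Hm^1(\Sigma),\qquad|U|\le4r_0\Hm^1(\Sigma).
\end{equation}

\emph{Step 3: Continuation from both sides.}
Fix one of the squares. By (a), the heights $t\in(\sigma r,2\sigma r)$ at which the segment $Q\cap\{x_2=t\}$ meets $J(z)$ have measure at most $\sigma r/4$. By slicing and Chebyshev's inequality we find such a height $t^+$ whose segment misses $J(z)$ and has the following properties. The restrictions $\gamma$ of $z$ and $R$ of $R_z$ to the segment are Sobolev functions and agree with the traces from both sides. They satisfy $\gamma'=R\e_1$, and $R\e_2\cdot R'\e_1=0$ by \eqref{eq:geod}. Finally,
$$2r\int_{-r}^r|R'|^2\le\frac4\sigma\int_Q|\nabla R_z|^2\le4\sigma^9 .$$
Choose $t^-\in(\sigma r,2\sigma r)$ in the same way for the segment at height $-t^-$, and put $T_Q=(-r,r)\times(-t^-,t^+)$.

For small $\sigma$, Theorem \ref{theo:ext} applies with $\ell=2r$ and $\eps=\sigma$ on either segment, after a rotation of coordinates by $\pi$ for the upper one. We obtain $z^\pm\in\Iso(T_Q)$ such that $z^\pm$ and its frame have the same traces as $z$ and $R_z$ on $\{x_2=\pm t^\pm\}$. Moreover, $|z^\pm|\le\|z\|_{L^\infty}+C$ and
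\begin{equation}\label{eq:zpm}
\Hm^1(J(z^\pm))\le C\sigma r,\qquad\int_{T_Q}|\nabla R_{z^\pm}|^2\le C\sigma^{-8}\int_Q|\nabla R_z|^2 .
\end{equation}
In a clamped square we take the identity for $z^+$, which has the same properties.

\emph{Step 4: The new interface.}
By (c), for small $h$ there is a set $P\subset B_{2r}\times I$ with
\begin{equation}\label{eq:P}
\Hm_h(\partial^*P\setminus\Gamma^h)\le C\sigma^2r,\qquad|P\triangle(B_{2r}^+\times I)|\le C\sigma^2r^2 .
\end{equation}
If $Q$ is clamped, we may assume that $P$ contains $(Q\cap S_D)\times I$, with \eqref{eq:P} still valid within $Q\times I$. To see this, let $\varphi\in C_c^\infty(B_{2r};[0,1])$ equal $1$ on $Q$, with $|\nabla\varphi|\le C/r$. The crack $\Gamma^h$ does not meet $S_D\times I$. So by (d) and \eqref{eq:P} the function $\varphi(1-\chi_P)$ has $BV(S_D\times I)$ norm at most $C\sigma^2r$. By the trace theorem, the inner trace of $\chi_P$ on $(Q\cap\partial S_D)\times I$ vanishes on an area of at most $C\sigma^2r$. Adding $S_D\times I$ to $P$ creates new boundary only there, and there $\Hm_h=\Hm^2$. The change of volume is at most $C\sigma^2r^2$.

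By Fubini's theorem and \eqref{eq:P} there is $\tau\in(\sigma^2r,\sigma r)$ such that, on $(Q\cap\{|x_2|=\tau\})\times I$, the traces of $\chi_P$ differ from $\chi_{\{x_2>0\}}$ on an area of at most $C\sigma r$. The set
$$P_Q^h=\big((P\cap\{|x_2|<\tau\})\cup\{x_2>\tau\}\big)\cap(T_Q\times I)$$
then satisfies, relative to $T_Q\times I$,
\begin{equation}\label{eq:PQ}
\Hm_h(\partial^*P_Q^h\setminus\Gamma^h)\le C\sigma r .
\end{equation}
By (d) it contains $(T_Q\cap S_D)\times I$.

\emph{Step 5: Conclusion.}
Define $z^h=\mathcal T^hz^+$ on each $P_Q^h$, $z^h=\mathcal T^hz^-$ on each $(T_Q\times I)\setminus P_Q^h$, and $z^h=\mathcal T^hz$ elsewhere. Then $z^h\in\A^h$.

As $\tau<t^\pm$, the traces match along the long sides of $T_Q$. So $z^h$ can jump only on the interfaces $\partial^*P_Q^h$, and over the sets $J(z)\setminus\bigcup T_Q$, the slits $J(z^\pm)$, and the short sides of $T_Q$. The short sides have length at most $4\sigma r_Q$. By (a), \eqref{eq:sum}, \eqref{eq:zpm} and \eqref{eq:PQ},
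$$\Hm_h(J_{z^h}\setminus\Gamma^h)\le\Hm^1(J(z)\setminus K)+\sigma+C\sigma\Hm^1(\Sigma).$$
By \eqref{eq:d}, \eqref{eq:dom} and \eqref{eq:zpm},
$$\limsup_{h\to0}\W^h(z^h)\le\W^0(z)+\sigma+C\sigma^{-8}\int_U\big(|\nabla R_z|^2+|d|^2\big).$$
Finally, $\limsup\|z^h-z\|_{L^2}\le C(1+\|z\|_{L^\infty})|U|^{1/2}$. By \eqref{eq:sum}, all errors become small if we choose first $\sigma$ and then $r_0$ small.
\end{proof}

\subsection{Passage to the limit}

By \eqref{eq:F}, $L(t,\cdot)$ is continuous on $L^2$ and lower semicontinuous under $L^1$ convergence, and $\dot L(t,\cdot)$ is continuous on $L^1$.

\begin{proof}[Proof of Theorem \ref{theo:main}.]
\emph{Step 1: Bounds and choice of the subsequence.}
Testing stability with $z(x)=(x',hx_3)$ gives $\W^h(y^h(t))+\|y^h(t)\|_{L^2}^2\le C$. So the power $\pi^h(t)=\dot L(t,y^h(t))$ is uniformly bounded. Conditions (i) and (iv) of Definition \ref{def:evol} then give $\Hm_h(\Gamma^h(t))\le C$.

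The functions $t\mapsto\Hm_h(\Gamma^h(t))$ and $t\mapsto m_h(\Gamma^h(t);x,r,\nu)$ are bounded and monotone. By Helly's theorem we pass to a subsequence along which they converge for all $t$ and all $(x,r,\nu)$ in a countable dense set. This is the subsequence of the theorem. It has the following property:
\begin{itemize}
\item[$(*)$] A set carried by $(\Gamma^h(t))$ along some further subsequence is carried along the whole sequence.
\end{itemize}
Indeed, given $(x,r,\nu)$ with $r$ small, pick $(\tilde x,\tilde r,\tilde\nu)$ in the countable set with $B_r(x)\subset B_{\tilde r}(\tilde x)\subset B_{2r}(x)$, $|\tilde x-x|\le r^2$ and $|\tilde\nu-\nu|\le r$. Restricting the sets $P$ to smaller discs shows that
$$m_h(\,\cdot\,;x,r,\nu)\le Cm_h(\,\cdot\,;\tilde x,\tilde r,\tilde\nu)+Cr^2\le Cm_h(\,\cdot\,;x,2r,\nu)+Cr^2,$$
and the middle term converges along the whole sequence.

\emph{Step 2: The limiting evolution.}
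The function $\pi=\limsup_h\pi^h$ is bounded and measurable. For each $t$ choose a further subsequence along which $\pi^h(t)\to\pi(t)$ and Proposition \ref{prop:comp} holds for $y^h(t)$. We call it the $t$-subsequence and denote the limit by $y(t)\in\A^0$. Then $\pi(t)=\dot L(t,y(t))$ and $\|y(t)\|_{L^2}\le C$.

By $(*)$, irreversibility and Lemma \ref{lemma:carried}(i), the sets $\Gamma_*$ and $J(y(s))$, $s\le t$, are carried by $(\Gamma^h(t))$. So are their countable unions, whose lengths are bounded by Lemma \ref{lemma:carried}(ii). Let $\Gamma(t)$ be such a union of maximal length. It contains $\Gamma_*$ and every $J(y(s))$ with $s\le t$, it increases with $t$, and it is carried by $(\Gamma^h(t))$. Write $\E^0(t)=\E^0(t,y(t),\Gamma(t))$. Each of the three terms of the energy is lower semicontinuous along the $t$-subsequence, and so
\begin{equation}\label{eq:lsc}
\E^0(t)\le\liminf\E^h(t)\quad\text{along the $t$-subsequence.}
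\end{equation}

\emph{Step 3: Stability and initial state.}
Let $z\in\A^0$, and take $z^h$ from Proposition \ref{prop:transfer} for $K=\Gamma(t)$ and the cracks $\Gamma^h(t)$. Stability at thickness $h$ reads
$$\W^h(y^h(t))+L(t,y^h(t))\le\W^h(z^h)+L(t,z^h)+\beta\Hm_h(J_{z^h}\setminus\Gamma^h(t))+\eps_h .$$
Passing to the limit along the $t$-subsequence and adding $\beta\Hm^1(\Gamma(t))$, we obtain
\begin{equation}\label{eq:stab}
\E^0(t)\le\E^0(t,z,\Gamma(t)\cup J(z)).
\end{equation}
In the same way, Proposition \ref{prop:transfer} for $K=\Gamma_*$ and the cracks $\Gamma_*\times I$ gives $\limsup_h\E^h(0)\le\E^0(0,z,\Gamma_*\cup J(z))$ for all $z\in\A^0$. With \eqref{eq:lsc} this proves the initial condition. The choice $z=y(0)$ shows that $\limsup_h\E^h(0)\le\E^0(0)$.

\emph{Step 4: Energy balance.}
By the last inequality, Definition \ref{def:evol}(iv) and Fatou's lemma,
\begin{equation}\label{eq:upper}
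\limsup_{h\to0}\E^h(t)\le\E^0(0)+\int_0^t\pi .
\end{equation}
For the opposite estimate let $s_1<s_2$ and test \eqref{eq:stab} at time $s_1$ with $y(s_2)$. By \eqref{eq:F},
$$\E^0(s_2)-\E^0(s_1)\ge\int_{s_1}^{s_2}\dot L(s,y(s_2))\,ds\ge(s_2-s_1)\big(\pi(s_2)-C\omega(s_2-s_1)\big).$$
For small $\delta>0$ and $\tau\in(0,\delta)$ we sum this over the partition of $[0,t]$ by the points $\tau+i\delta$, $i\ge0$. This gives
$$\E^0(t)-\E^0(0)\ge\delta\sum_{\tau+i\delta\le t}\pi(\tau+i\delta)-C\delta-C\omega(\delta).$$
Averaging over $\tau$ and letting $\delta\to0$, we get $\E^0(t)\ge\E^0(0)+\int_0^t\pi$. In view of \eqref{eq:lsc} and \eqref{eq:upper}, equality holds. Thus $(y,\Gamma)$ is a quasistatic evolution, and $\limsup_h\E^h(t)\le\E^0(t)$.

\emph{Step 5: Convergence.}
Along the $t$-subsequence the total energy now converges, and hence so does each of its three lower semicontinuous terms. By Step 1, $\Hm_h(\Gamma^h(t))\to\Hm^1(\Gamma(t))$ along the whole sequence. Every weak* limit of the projected measures dominates $\Hm^1\lfloor\Gamma(t)$ by Lemma \ref{lemma:carried}, and has no larger mass. This proves (ii).

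Any subsequence has a further one along which Proposition \ref{prop:comp} applies to $y^h(t)$, with some limit $\hat y$. By $(*)$, the set $\Gamma(t)\cup J(\hat y)$ is carried by $(\Gamma^h(t))$. Its length is therefore at most $\Hm^1(\Gamma(t))$, so that $J(\hat y)\subset\Gamma(t)$. By \eqref{eq:stab}, along this subsequence
$$\E^0(t)\le\E^0(t,\hat y,\Gamma(t))\le\liminf\E^h(t)\le\limsup\E^h(t)\le\E^0(t).$$
This proves (i), the minimality of $\hat y$, and the separate convergence of $\W^h(y^h(t))$ and $L(t,y^h(t))$. Finally, Fatou's lemma applied to $F-c|y|^2+C\ge0$ shows that $\limsup\|y^h(t)\|_{L^2}\le\|\hat y\|_{L^2}$. Hence $y^h(t)\to\hat y$ in $L^2$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exist}.]
By Theorem \ref{theo:main} it suffices to construct $\eps$-evolutions of $\E^h$ for all $h,\eps>0$. Let $\tau=T/N$ and $\Gamma_{-1}=\Gamma_*\times I$. For $i=0,\dots,N$ let $y_i$ minimize $z\mapsto\E^h(i\tau,z,\Gamma_{i-1}\cup J_z)$ up to an error $\tau^2$, and put $\Gamma_i=\Gamma_{i-1}\cup J_{y_i}$. Set $(y(t),\Gamma(t))=(y_i,\Gamma_i)$ for $i\tau\le t<(i+1)\tau$.

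Comparison with $(x',hx_3)$ gives $\W^h(y_i)+\|y_i\|_{L^2}^2\le C$. Consequently, stability only needs to be checked for competitors with $\|z\|_{L^2}\le C$. For these, and for $y_i$, replacing $t$ by $i\tau$ changes the energy by at most $C\tau$. So stability holds with error $C\tau$. Testing the $(i+1)$-st problem with $y_i$ and summing over $i$ gives the energy inequality with error $N\tau^2=T\tau$. Conditions (i) and (ii) of Definition \ref{def:evol} hold by construction. It remains to choose $N$ large.
\end{proof}

\end{document}
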